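\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vc}{\mathbf}
\newcommand{\vr}{\varrho}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Os}{O_*}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Low Mach number and sharp interface limit\\ for the Navier--Stokes--Korteweg system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes--Korteweg system for a liquid--vapour flow in $\R^3$, with constant viscosities, interface thickness $\ep$ and Mach number $\sqrt\ep$. We prove that finite energy weak solutions converge to the classical solution of the incompressible two-phase Navier--Stokes equations with surface tension, for as long as that solution exists. No convergence of the energy is assumed at positive times, and the data may carry sound waves of any finite energy. On arbitrary time intervals, subsequences converge to a dissipative solution.
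\end{abstract}

\tableofcontents

\section{Introduction and main results}

This paper deals with the passage from one compressible fluid with a diffuse phase boundary to two incompressible fluids separated by a sharp interface.

In $(0,T)\times\R^3$ we take the isothermal Navier--Stokes--Korteweg system
\begin{gather}
\partial_t\vr+\Div(\vr\vc u)=0,\label{cont}\\
\partial_t(\vr\vc u)+\Div(\vr\vc u\otimes\vc u)+\frac1\ep\nabla p(\vr)
=\mu\Delta\vc u+\lambda\nabla\Div\vc u+\ep\vr\nabla\Delta\vr,\label{mom}
\end{gather}
with constants $\mu>0$, $\lambda\ge0$ and pressure $p=\vr W'-W$. The free energy $W\ge0$ is smooth on $(0,\infty)$, and $W,p$ are continuous on $[0,\infty)$. We assume that $W$ vanishes exactly at the vapour and liquid densities $0<\vr_-<\vr_+$, that $W''(\vr_\pm)>0$, and that for large $\vr$
\begin{equation}\label{growth}
C^{-1}\vr^\gamma\le W(\vr)\le C\vr^\gamma,\qquad \vr|W'(\vr)|\le CW(\vr),\qquad 2<\gamma<6 .
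\end{equation}
The usual example is $W=(\vr-\vr_-)^2(\vr-\vr_+)^2$. The initial and far field conditions are
\begin{equation}\label{ic}
(\vr,\vr\vc u)(0)=(\vr_{0,\ep},\vr_{0,\ep}\vc u_{0,\ep}),\qquad
(\vr,\vc u)\to(\vr_-,0)\ \text{ as }|x|\to\infty .
\end{equation}

Formally, as $\ep\to0$, the liquid fills a region $\Omega(t)$ with boundary $\Gamma(t)$ and indicator function $\bar\chi$, and
\begin{equation}\label{target}
\begin{gathered}
\vr_{\bar\chi}(\partial_t\vc V+\vc V\cdot\nabla\vc V)+\nabla P=\mu\Delta\vc V+\sigma\vc H\,\delta_{\Gamma(t)},\\
\Div\vc V=0,\qquad \partial_t\bar\chi+\vc V\cdot\nabla\bar\chi=0 .
\end{gathered}
\end{equation}
Here $\vc H$ is the mean curvature vector, $\delta_\Gamma$ is the surface measure, and
\[
\vr_\chi=\vr_-+(\vr_+-\vr_-)\chi,\qquad \sigma=\int_{\vr_-}^{\vr_+}\sqrt{2W(y)}\,dy .
\]

Our aim is to prove this limit. That a low Mach number scaling leads to the Young--Laplace law was shown by Hermsd\"orfer, Kraus and Kr\"oner \cite{HKK}. The closest rigorous result is that of Abels, Daube, Kraus and Kr\"oner \cite{ADKK,Da}. They obtain weak solutions of the two-phase problem under the hypothesis that the energy of the solutions converges. To our knowledge, it has remained open to derive \eqref{target} from hypotheses on the initial data alone. Unconditional results are available for incompressible Navier--Stokes/Allen--Cahn models \cite{HL,AFM}, building on the relative energies of \cite{FH,FLS}. They rely on diffusion in the phase equation, and diffuse interface models can have the wrong limit when this diffusion is too weak \cite{AL}. Equation \eqref{cont} has no diffusion. See also \cite{Le,LL} for low Mach number limits of two-fluid models without surface tension.

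There are two difficulties. The first is sound. For ill-prepared data, part of the initial energy is acoustic, and it must be removed from the energy balance before a uniqueness argument can be used. We follow the scheme that Caggio, Donatelli, Ne\v casov\'a and Sun \cite{CDNS} use on thin domains, whose ingredients go back to \cite{DG,M,FN}. One writes the equations in Lighthill's form, inserts a regularized acoustic wave in the relative energy, eliminates the nonlinear terms by dispersion, and removes the regularization last. Here the wave is first scattered by the liquid, and then travels through a medium whose phases are not known a priori. We show that it outruns the liquid.

The second difficulty is the capillary stress $\ep\nabla\vr\otimes\nabla\vr$. Changing the width of the transition layer by a small factor $1+h$ changes the surface tension by $O(h)$, but the energy only by $O(h^2)$. Thus the energy defect bounds the stress defect only through its square root, which is useless in Gronwall's lemma. In \cite{AFM} this term is handled with the Allen--Cahn dissipation. We obtain a linear bound from the momentum equation, tested with a field of size $\ep$ built from the density itself (Proposition \ref{equi}). This is the main new estimate.

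Space integrals are over $\R^3$ unless indicated. We write $\mathcal M$ for the finite Radon measures on $\R^3$, scalar or matrix valued, and $L^\infty(0,T;\mathcal M)$ for bounded weakly-$*$ measurable families. For $\chi\in BV$ we put $\vc n=\nabla\chi/|\nabla\chi|$. Constants $C$ do not depend on $\ep$, and $C_W$ depends only on $W$. We fix $0<\iota<\frac14\min(\vr_-,\vr_+-\vr_-)$ and set
\[
e_\ep=\frac\ep2|\nabla\vr|^2+\frac{W(\vr)}\ep,\qquad
\mathcal D(\vc u,\vc w)=\int\mu\nabla\vc u:\nabla\vc w+\lambda\Div\vc u\Div\vc w\,dx .
\]

\subsection{Weak solutions to the Korteweg system}

We have $\ep^{-1}\nabla p-\ep\vr\nabla\Delta\vr=\Div\mathbb K$, where
\begin{equation}\label{K}
\mathbb K=\Big(\frac{p(\vr)}\ep+\frac\ep2|\nabla\vr|^2-\ep\Div(\vr\nabla\vr)\Big)\mathbb I+\ep\nabla\vr\otimes\nabla\vr .
\end{equation}
The data always satisfy $\vr_{0,\ep}\ge0$, $\vr_{0,\ep}-\vr_-\in H^1$ and $\sqrt{\vr_{0,\ep}}\vc u_{0,\ep}\in L^2$. Their energy $\int\frac12\vr|\vc u|^2+e_\ep\,dx$ is denoted by $E_{0,\ep}$.

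\begin{defn}\label{weak}
A pair $(\vr,\vc u)$ is a weak solution of \eqref{cont}--\eqref{ic} if the following hold.

$\bullet$ $\vr\ge0$, $\vr-\vr_-\in L^\infty(0,T;H^1)\cap C([0,T];L^2_{loc})$ and $\vc u\in L^2(0,T;H^1)$. The momentum $\vr\vc u$ is continuous in time with values in distributions, and the initial values are attained.

$\bullet$ There is a positive semidefinite $\mathbb M\in L^\infty(0,T;\mathcal M)$ such that \eqref{cont} and
\begin{equation}\label{wmom}
\partial_t(\vr\vc u)+\Div\big(\vr\vc u\otimes\vc u+\mathbb K+\mathbb M+\tfrac12(\operatorname{tr}\mathbb M)\mathbb I\big)=\mu\Delta\vc u+\lambda\nabla\Div\vc u
\end{equation}
hold in distributions.

$\bullet$ With $E_\ep(t)=\int\frac12\vr|\vc u|^2+e_\ep\,dx+\frac12\operatorname{tr}\mathbb M(t)(\R^3)$, for a.e. $t$,
\begin{equation}\label{ei}
E_\ep(t)+\int_0^t\mathcal D(\vc u,\vc u)\le E_{0,\ep}.
\end{equation}
\end{defn}

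The case $\mathbb M=0$ gives the ordinary finite energy weak solutions, so our theorems cover these, and strong solutions as well. We allow the capillary defect $\mathbb M$ because it gives global existence with constant viscosities.

\begin{prop}\label{exist}
For all such data and every $T>0$ there is a weak solution.
\end{prop}

\subsection{Main results}

We begin with the target system. A \emph{classical solution} of \eqref{target} on $[0,T]$ is one for which $\Omega(t)$ is bounded, $\Gamma(t)$ is a smoothly evolving closed surface, and
\[
\vc V\in C^1([0,T]\times\R^3)\cap H^1((0,T)\times\R^3),\qquad
\vc V,\ \partial_t\vc V,\ \nabla\vc V,\ \nabla^2\vc V\in L^\infty .
\]
Since the viscosity is the same in both phases, the transmission conditions make $\nabla\vc V$ continuous across $\Gamma$. For the local existence theory see \cite{PS}.

The next notion is modelled on those of \cite{Ab,FGSW}.

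\begin{defn}\label{diss}
A pair $(\chi,\vc v)$ is a dissipative solution of \eqref{target} with data $(\chi_0,\vc v_0)$ and energy $E$ if the following hold.

$\bullet$ $\chi\in L^\infty(0,T;BV(\R^3;\{0,1\}))\cap C([0,T];L^1_{loc})$, $\vc v\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, and
\[
\Div\vc v=0,\qquad\partial_t\chi+\Div(\chi\vc v)=0,\qquad\chi(0)=\chi_0 .
\]

$\bullet$ There is $\mathfrak R\in L^\infty(0,T;\mathcal M)$ such that, for all solenoidal $\phi\in C_c^\infty([0,T)\times\R^3)$,
\begin{multline}\label{lmom}
\int_0^T\!\!\int\vr_\chi\vc v\cdot\partial_t\phi+(\vr_\chi\vc v\otimes\vc v-\mu\nabla\vc v):\nabla\phi\,dx\,dt\\
+\int_0^T\!\!\int\nabla\phi:d\big(\sigma\vc n\otimes\vc n|\nabla\chi|+\mathfrak R\big)dt=-\int\vr_{\chi_0}\vc v_0\cdot\phi(0)\,dx .
\end{multline}

$\bullet$ There is a function $\mathfrak d\ge0$ such that, for a.e. $t$, $|\mathfrak R(t)|(\R^3)\le C_W\mathfrak d(t)$ and
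\begin{equation}\label{lei}
\int\frac12\vr_\chi|\vc v|^2dx+\sigma|\nabla\chi|(\R^3)+\mathfrak d(t)+\mu\int_0^t\|\nabla\vc v\|_{L^2}^2\le E .
\end{equation}
\end{defn}

To describe the sound in the data, fix $b\in C_c^\infty(0,\infty)$ with $b(y)=(y-\vr_\pm)/\vr_\pm$ for $|y-\vr_\pm|\le\iota$. The compressibilities of the two phases are $\kappa_\pm=1/(\vr_\pm^2W''(\vr_\pm))$. Let $\chi_0$ be the indicator function of a bounded open set $\Omega_0$ with smooth boundary $\Gamma_0$. Put $\vr_0=\vr_{\chi_0}$ and $\kappa_0=\kappa_-+(\kappa_+-\kappa_-)\chi_0$. We assume that
\begin{equation}\label{data}
\begin{gathered}
E_{0,\ep}\to E_0<\infty,\qquad\vr_{0,\ep}\to\vr_0\ \text{ in }L^1_{loc},\\
\vr_{0,\ep}\vc u_{0,\ep}\to\vc m_0,\qquad b(\vr_{0,\ep})/\sqrt\ep\to\kappa_0q_0\quad\text{in distributions},
\end{gathered}
\end{equation}
with $\vc m_0,q_0\in L^2$. By the Lax--Milgram lemma, $\vc m_0=\vr_0\vc v_0+\nabla\Phi_0$ with unique $\vc v_0,\nabla\Phi_0\in L^2$ such that $\Div\vc v_0=0$. The acoustic energy of the data is
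\[
E_{ac}=\frac12\int\kappa_0q_0^2+\frac{|\nabla\Phi_0|^2}{\vr_0}\,dx .
\]

Our first result holds on any time interval.

\begin{thm}\label{main1}
Let $(\vr_\ep,\vc u_\ep)$ be weak solutions whose data satisfy \eqref{data}. Every sequence $\ep\to0$ has a subsequence along which
\[
\vr_\ep\to\vr_\chi\ \text{ in }C([0,T];L^2_{loc}),\qquad\vc u_\ep\rightharpoonup\vc v\ \text{ in }L^2(0,T;H^1),
\]
where $(\chi,\vc v)$ is a dissipative solution with data $(\chi_0,\vc v_0)$ and energy $E_0-E_{ac}$.
\end{thm}

The second result identifies the limit.

\begin{thm}\label{main2}
Assume in addition that
\begin{equation}\label{data2}
E_0=\sigma|\Gamma_0|+\frac12\int\vr_0|\vc v_0|^2dx+E_{ac},
\end{equation}
and that \eqref{target} has a classical solution $(\bar\chi,\vc V)$ on $[0,T]$ with data $(\chi_0,\vc v_0)$. Then, as $\ep\to0$,
\[
\vr_\ep\to\vr_{\bar\chi}\ \text{ in }C([0,T];L^2_{loc}),\qquad\vc u_\ep\to\vc V\ \text{ in }L^2(0,T;L^2_{loc}).
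\]
Moreover, $e_\ep\to\sigma\delta_\Gamma$ and $\ep\nabla\vr_\ep\otimes\nabla\vr_\ep\to\sigma\vc n\otimes\vc n\,\delta_\Gamma$ weakly-$*$ in $L^\infty(0,T;\mathcal M)$.
\end{thm}

\begin{rem}
Conditions \eqref{data} and \eqref{data2} concern only the data and involve no smallness. Let $Q'=\sqrt{2W(Q)}$ with $Q(\pm\infty)=\vr_\pm$, and let $d_{\Gamma_0}$ be the signed distance, positive in $\Omega_0$. Both conditions hold for
\[
\vr_{0,\ep}=Q(d_{\Gamma_0}/\ep)+\sqrt\ep\,\vr^{(1)},\qquad\vc u_{0,\ep}=\vc V(0)+\nabla\Phi_0/\vr_0,
\]
with arbitrary $\vr^{(1)}\in C_c^\infty$ and $\nabla\Phi_0\in L^2$. Well-prepared data are the case $E_{ac}=0$.
\end{rem}

\begin{rem}
The convergence of the interfacial energy, which is a hypothesis in \cite{ADKK}, is a conclusion of Theorem \ref{main2}.
\end{rem}

\section{Uniform bounds}\label{ub}

We usually omit the index $\ep$ from $\vr,\vc u,\mathbb M$. At each time, split $\R^3$ into two essential sets and a residual set,
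\[
A_\pm=\{|\vr-\vr_\pm|\le\iota\},\qquad A_{res}=\R^3\setminus(A_+\cup A_-).
\]
By \eqref{ei} and the hypotheses on $W$, uniformly in time,
\begin{gather}
\|\sqrt\vr\vc u\|_{L^2}+\sqrt\ep\|\nabla\vr\|_{L^2}+\|\nabla\vc u\|_{L^2(0,T;L^2)}\le C,\label{b1}\\
\int\operatorname{dist}(\vr,\{\vr_-,\vr_+\})^2dx+\int_{A_{res}}(1+\vr^\gamma+|p(\vr)|)\,dx\le C\ep .\label{b2}
\end{gather}
As in \cite{Mo}, let $\psi(y)=\int_{\vr_-}^y\sqrt{2W}\,\one_{[\vr_-,\vr_+]}$. Then $\psi(\vr)\in L^1$ and $|\nabla\psi(\vr)|\le e_\ep$. Sobolev's inequality bounds $\psi(\vr)$ in $L^{3/2}$, so that
\begin{equation}\label{b3}
|A_+|+\|\vr-\vr_-\|_{L^2}+\|\psi(\vr)\|_{BV}\le C .
\end{equation}
Using $\|\vc u\|_{L^6}\le C\|\nabla\vc u\|_{L^2}$ on $A_{res}$, we also get
\begin{equation}\label{b4}
\|\vc u\|_{L^2}^2\le C+C\ep^{2/3}\|\nabla\vc u\|_{L^2}^2 .
\end{equation}
Thus $\vc u$ is bounded in $L^2(0,T;H^1)$, and $\vr\vc u$ in $L^\infty(0,T;L^2+L^1)$.

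The identity $\partial_t\vr=-\vc u\cdot\nabla\vr-\vr\Div\vc u$ holds in $L^2(0,T;L^{3/2}_{loc})$. The chain rule gives, for $B\in C_c^\infty(0,\infty)$,
\begin{equation}\label{ren}
\partial_tB(\vr)+\Div(B(\vr)\vc u)=(B(\vr)-\vr B'(\vr))\Div\vc u .
\end{equation}
Set $s=b(\vr)/\sqrt\ep$, which is bounded in $L^\infty(0,T;L^2)$. On $A_\pm$ we have $1+b=\vr b'=\vr/\vr_\pm$ and $p=b/\kappa_\pm+O(W)$. Hence the equations take Lighthill's form
\begin{gather}
\sqrt\ep\,\partial_ts+\Div\big((1+b(\vr))\vc u\big)=F,\qquad\|F\|_{L^1}\le C\sqrt\ep\|\nabla\vc u\|_{L^2},\label{L1}\\
\sqrt\ep\,\partial_t(\vr\vc u)+\nabla q_\ep=\sqrt\ep\big(\mu\Delta\vc u+\lambda\nabla\Div\vc u+\ep\nabla\Div(\vr\nabla\vr)-\Div\mathbb T\big).\label{L2}
\end{gather}
Here $F=(1+b-\vr b')\Div\vc u$ is supported in $A_{res}$, $q_\ep=s(\one_{A_-}/\kappa_-+\one_{A_+}/\kappa_+)$, and $\mathbb T$ is bounded in $L^\infty(0,T;\mathcal M)$.

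\begin{proof}[Proof of Proposition \ref{exist}]
Fix $\ep$. We use the standard semi-Galerkin scheme. Take increasing finite dimensional spaces $X_N\subset C_c^\infty(\R^3;\R^3)$ whose union is sequentially dense in $C_c^\infty$. Approximate $\vr_{0,\ep}$ in the $H^1$ distance by smooth positive functions $\vr_N^0$ equal to $\vr_-$ near infinity. Let $\vc u_N(0)$ be the projection of $\sqrt{\vr_{0,\ep}/\vr_N^0}\,\vc u_{0,\ep}$ on $X_N$ in $L^2(\vr_N^0dx)$.

Solve \eqref{cont} by characteristics with velocity $\vc u_N(t)\in X_N$, and impose \eqref{mom} against $X_N$. A contraction argument gives a local solution, and testing with $\vc u_N$ gives the energy equality. All norms on $X_N$ are equivalent, so the dissipation keeps $\vr_N$ smooth and positive, and the solution is global.

The bounds \eqref{b1}--\eqref{b4} hold uniformly in $N$. Along a subsequence, $\vr_N$ converges in $C([0,T];L^k_{loc})$ for $k<6$, and $\vc u_N$ converges weakly in $L^2(0,T;H^1)$. The momentum converges in $C_{\rm weak}([0,T];L^{12/7}_{loc})$, hence strongly in $L^2(0,T;H^{-1}_{loc})$. Since $\gamma<6$, all terms pass to the limit except those containing $\ep\nabla\vr_N\otimes\nabla\vr_N$. This tensor tends to $\ep\nabla\vr\otimes\nabla\vr+\mathbb M$ with $\mathbb M\ge0$, which gives \eqref{wmom}. Lower semicontinuity gives \eqref{ei}.
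\end{proof}

\section{Energy and dispersive estimates}\label{ac}

On the fast time scale $\tau=t/\sqrt\ep$ the interface does not move, and sound obeys
\begin{equation}\label{trans}
\kappa_0\partial_\tau q+\Div(\vr_0^{-1}\nabla\Phi)=0,\qquad\partial_\tau\nabla\Phi+\nabla q=0 .
\end{equation}
This system generates a unitary group $\mathcal U(\tau)$ on the space $\mathcal H$ of pairs $(q,\nabla\Phi)\in L^2\times L^2$, with squared norm $\int\kappa_0q^2+\vr_0^{-1}|\nabla\Phi|^2$. Let $\mathcal U_0$ be the free group, with coefficients $\kappa_-,\vr_-$ and sound speed $c=(\kappa_-\vr_-)^{-1/2}$. It is unitary for the corresponding free norm, which is equivalent.

Fix $L$ with $\overline{\Omega}_0\subset B_L$. Let $\mathcal H_c$ be the dense subspace of pairs with $q,\Phi\in C_c^\infty$. For $G\in\mathcal H_c$, Huygens' principle shows that $\mathcal U_0(\tau)G$ vanishes on $B_L$ for large $\tau$. From then on it solves \eqref{trans}. Therefore
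\begin{equation}\label{wave}
\mathcal WG=\mathcal U(-\tau)\mathcal U_0(\tau)G\quad\text{is independent of $\tau$ for large $\tau$.}
\end{equation}
The following lemma is classical in substance. We give the argument of Lax and Phillips \cite{LP}, since our coefficients are discontinuous.

\begin{lem}\label{complete}
$\mathcal W\mathcal H_c$ is dense in $\mathcal H$.
\end{lem}

\begin{proof}
The generator of $\mathcal U$ has no eigenvalues. For the eigenvalue $0$ this is immediate. For any other, $q\in H^1$ solves a Helmholtz equation in each component of $\R^3\setminus\Gamma_0$. It vanishes in the unbounded one by Rellich's theorem. Its Cauchy data then vanish on the adjacent components of $\Gamma_0$, and unique continuation gives $q=0$ in one component after another.

The domain of the generator embeds compactly in $L^2_{loc}$: use $q\in H^1$, and Caccioppoli's inequality for $\Phi$. By the RAGE theorem \cite[Theorem XI.115]{RS}, the local energy of every solution tends to zero in time average. So for $Z\in\mathcal H$ there are $\tau_k\to\infty$ such that $Z_k=\mathcal U(\tau_k)Z\to0$ in $L^2(B_{5L})$.

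Let $D_\pm^0$ be the data whose free solution vanishes for $|x|<\pm c\tau$. In $\R^3$ these two spaces are orthogonal complements for the free norm \cite[Chapter IV]{LP}. Put $D_\pm=\mathcal U_0(\pm L/c)D_\pm^0$, so that $\mathcal U(\pm\tau)=\mathcal U_0(\pm\tau)$ on $D_\pm$ for $\tau\ge0$. By density, $\mathcal W$ extends to $\mathcal H$ as the strong limit in \eqref{wave}. It intertwines the groups and is the identity on $D_+$.

Suppose that $Z$ is orthogonal to the range of $\mathcal W$. Then $Z_k\perp D_+$, for both scalar products, because elements of $D_+$ vanish on $B_L$. Hence $\mathcal U_0(-2L/c)Z_k\in D_-$. Cutting off $q$, and $\Phi$ minus its mean on $B_{5L}$, we can change $Z_k$ by $o(1)$ so that it vanishes on $B_{4L}$. On such data the two groups agree for $|\tau|\le2L/c$. Thus $\mathcal U(\tau_k-2L/c)Z$ is within $o(1)$ of $D_-$. Going back to time $0$, we find that $Z$ is within $o(1)$ of an element vanishing for $|x|<c\tau_k-L$. So $Z=0$.
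\end{proof}

Viscosity damps sound at a rate of order one, and our test wave must account for this. For $G\in\mathcal H_c$ write $\mathcal U_0(\tau)G=(-\partial_\tau\Phi_G,\nabla\Phi_G)$, where $\Phi_G$ solves the wave equation with compactly supported data. With $\alpha=(\mu+\lambda)/(2\vr_-)$, put
\[
\tilde\Phi(t)=e^{\alpha t\Delta}\Phi_G(t/\sqrt\ep),\qquad\vc w=\nabla\tilde\Phi/\vr_-,\qquad\tilde q=-\sqrt\ep(\partial_t-2\alpha\Delta)\tilde\Phi .
\]
A direct computation gives
\begin{equation}\label{corr}
\vr_-\partial_t\vc w+\frac{\nabla\tilde q}{\sqrt\ep}=\mu\Delta\vc w+\lambda\nabla\Div\vc w,\qquad
\kappa_-\partial_t\tilde q+\frac{\Div\vc w}{\sqrt\ep}=\sqrt\ep\,\kappa_-\alpha^2\Delta^2\tilde\Phi .
\end{equation}
All $H^k$ norms of $(\tilde q,\vc w)$ are bounded uniformly in $\ep$ and $t$. Hence $N(t)=\frac12\int\vr_-|\vc w|^2+\kappa_-\tilde q^2$ satisfies
\begin{equation}\label{N}
N'+\mathcal D(\vc w,\vc w)=O(\sqrt\ep).
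\end{equation}
By Kirchhoff's formula, the derivatives of $\Phi_G$ are $O((1+\tau)^{-1})$ and are supported in a shell of fixed width around $|x|=c\tau$. The heat kernel has bounded first moment for $t\le T$. This yields the dispersive estimate
\begin{equation}\label{disp}
|\nabla^k(\tilde q,\vc w)(t,x)|\le\frac{C_{G,k}}{(1+\tau)(1+||x|-c\tau|)},\qquad\tau=\frac t{\sqrt\ep},\quad 0\le t\le T .
\end{equation}

\section{Weak to dissipative limit}\label{ww}

In this section we prove all of Theorem \ref{main1} except the energy inequality.

\subsection{Compactness of the density}

By \eqref{b2}, $\vr-\vr_--(\vr_+-\vr_-)\psi(\vr)/\sigma\to0$ in $L^\infty(0,T;L^2)$. By \eqref{b3}, the values $\psi(\vr(t))$ lie in a compact subset of $L^2_{loc}$. By \eqref{cont}, $\vr$ is equicontinuous in time with values in distributions. Along a subsequence, therefore,
\begin{equation}\label{conv}
\vr\to\vr_\chi,\quad\psi(\vr)\to\sigma\chi\ \text{ in }C([0,T];L^2_{loc}),\qquad\vc u\rightharpoonup\vc v\ \text{ in }L^2(0,T;H^1),
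\end{equation}
with $\chi\in L^\infty(0,T;BV(\R^3;\{0,1\}))$ and $\chi(0)=\chi_0$. Equation \eqref{L1} gives $\Div\vc v=0$, and then \eqref{cont} gives the transport equation for $\chi$. Also $\sqrt\vr\vc u\rightharpoonup\sqrt{\vr_\chi}\vc v$ weakly-$*$ in $L^\infty(0,T;L^2)$. We may assume that, weakly-$*$ in $L^\infty(0,T;\mathcal M)$,
\[
e_\ep+\tfrac12\operatorname{tr}\mathbb M\to\mathfrak e,\qquad
\ep\nabla\vr\otimes\nabla\vr+\mathbb M\to\mathfrak N,\qquad
\vr\vc u\otimes\vc u\to\vr_\chi\vc v\otimes\vc v+\mathfrak K .
\]
Here $\mathfrak K\ge0$, and $\mathfrak e\ge\sigma|\nabla\chi|$ because $e_\ep\ge|\nabla\psi(\vr)|$.

\subsection{Equipartition of the interfacial energy}

Fix a unit vector $\vc e$, and choose coordinates $x=(x',x_3)$ in which $\vc e=\vc e_3$. Write $D=\ep\nabla=(D',D_3)$ and $I=[\vr_--\iota,\vr_++\iota]$. As the wells are nondegenerate, there is $g\in C_c^\infty(\R)$ with $g^2=2W$ on $I$ and $g>0$ on $(\vr_-,\vr_+)$. It changes sign at $\vr_\pm$. Set
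\[
r=D_3\vr-g(\vr),\qquad d_\ep=e_\ep-\partial_3\psi(\vr)\in[0,2e_\ep].
\]
The function $d_\ep$ is the relative energy density of \cite{FLS}, for a constant direction. Where $\vr\in[\vr_-,\vr_+]$ we have $2\ep d_\ep=r^2+|D'\vr|^2$, and elsewhere $d_\ep=e_\ep$. Hence
\begin{equation}\label{coer}
r^2+|D'\vr|^2+\operatorname{dist}(\vr,[\vr_-,\vr_+])^2+(1+W(\vr))\one_{\vr\notin I}\le C_W\,\ep d_\ep .
\end{equation}

\begin{prop}\label{equi}
For every $\varphi\in C_c^\infty((0,T)\times\R^3)$,
\[
\limsup_{\ep\to0}\Big|\frac1\ep\iint\varphi\,g(\vr)\,r\,dx\,dt\Big|\le C_W\iint|\varphi|\,d(\mathfrak e-\sigma\partial_3\chi)\,dt .
\]
\end{prop}

\begin{proof}
For a finite positive measure $\nu$ on $\R^3$, let $\nu_\ep$ be its image under $x\mapsto\ep x$. We write $h=\Os$ if $|h|^2\le\nu_\ep*(\ep d_\ep)$ a.e., for some $\nu$ depending only on $W$. This class is stable under sums, under multiplication by bounded functions and, by Jensen's inequality, under convolution with any $\nu_\ep$. We write $\Os^2$ for a function bounded by the square of such an $h$.

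Since $d_\ep$ is bounded in $L^\infty(0,T;L^1)$ and $\varphi$ is uniformly continuous,
\begin{equation}\label{O2}
\limsup_{\ep\to0}\iint|\varphi|\,\big(\ep^{-1}|\Os^2|+\operatorname{tr}\mathbb M\big)\le C_W\iint|\varphi|\,d(\mathfrak e-\sigma\partial_3\chi)\,dt .
\end{equation}

\emph{Step 1: a regularized density.} Let $S$ be smooth, with $S(y)=y$ on $I$ and $S'$ compactly supported. Let $\eta_\ep$ be a standard mollifier at scale $\ep$ in the variable $x'$. Define $\zeta$ as the bounded solution of
\[
(D_3+1)\zeta=\eta_\ep*\big[(g+S)(\vr)\big].
\]
It is obtained by a further convolution in $x_3$ with $\ep^{-1}e^{-x_3/\ep}\one_{x_3>0}$. Both $\zeta$ and $D\zeta$ are bounded.

Since $D'\vr=\Os$, the right-hand side equals $(g+S)(\vr)+\Os$. By \eqref{coer}, the same is true of $(D_3+1)S(\vr)=S'(\vr)(g(\vr)+r)+S(\vr)$. Subtracting and inverting $D_3+1$ gives $\zeta-S(\vr)=\Os$. Also $S(\vr)-\vr=\Os$. Consequently
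\begin{equation}\label{zeta}
\zeta-\vr=\Os,\qquad D'\zeta=\Os,\qquad\tilde r:=D_3\zeta-g(\zeta)=\Os .
\end{equation}

\emph{Step 2: the test function.} Fix $\vr_-<\vr_1<\vr_2<\vr_3<\vr_4<\vr_+$ and a smooth function $\theta$, equal to $0$ on $(-\infty,\vr_2]$ and to $1$ on $[\vr_3,\infty)$. Choose smooth functions $a\ge a_0>0$ and $\beta$ on $\R$, constant near $\pm\infty$, with $\beta=0$ on $(-\infty,\vr_2]$ and
\begin{equation}\label{ab}
a(y)=\frac{\vr_+\,g(y)}{y(\vr_+-y)},\qquad\beta'(y)=\frac{\theta(y)}{y\,a(y)}\qquad\text{on }J=[\vr_1,\vr_++\iota].
\end{equation}
This is possible because $g$ has a simple zero at $\vr_+$. Logarithmic differentiation of $a$ shows that
\begin{equation}\label{id}
y\,g\,a'/a-y\,a+2g-y\,g'=0\qquad\text{on }J .
\end{equation}
Let $X$ be the bounded solution of
\[
D_3X=a(\zeta)\big(\beta(\zeta)-X\big)=:f,
\]
obtained by integrating from $x_3=-\infty$. Then $|X|\le\sup|\beta|$. Put $k_\ep(x_3)=\ep^{-1}e^{-a_0|x_3|/\ep}$. Taking difference quotients in the equation gives, for any derivative $\partial$ in space or time,
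\begin{equation}\label{dX}
|\partial X|\le C_W\,k_\ep*_{x_3}|\partial\zeta|\le K_\ep*\big(\one_{\vr\le C_W}|\partial\vr|\big),
\end{equation}
where $K_\ep=\ep^{-3}K(\cdot/\ep)$ and $K\in L^1\cap L^\infty$. So $DX$ and $Df$ are bounded, while $D'X=\Os$ and $D'f=\Os$.

Next we show that
\begin{equation}\label{down}
X\one_{\zeta<\vr_1}=\Os .
\end{equation}
Suppose $\zeta(x)<\vr_1$ and $X(x)\ne0$. Then there is a last $z<x_3$ with $\zeta(x',z)=\vr_2$. Since $\beta(\zeta)=0$ on $(z,x_3)$, we have $|X(x)|\le C_We^{-a_0(x_3-z)/\ep}$. Integrating $\tilde r^2\ge-2g(\zeta)D_3\zeta$ from $z$ to the next point where $\zeta=\vr_1$ gives
\[
\frac1\ep\int_z^{x_3}\tilde r^2\ge2\big(\psi(\vr_2)-\psi(\vr_1)\big)>0 .
\]
Thus $X(x)^2\le C_W(k_\ep*_{x_3}\tilde r^2)(x)$, which proves \eqref{down}.

Now $D_3f=(fa'/a+a\beta')D_3\zeta-af$, with $a,\beta$ evaluated at $\zeta$. By \eqref{zeta}, with $g$ also evaluated at $\zeta$,
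\[
\zeta D_3f+(2g-\zeta g')f=\big(\zeta ga'/a-\zeta a+2g-\zeta g'\big)f+\zeta a\beta'g+\Os .
\]
The right-hand side is $\theta(\zeta)g(\zeta)+\Os$. Where $\zeta\in J$, this follows from \eqref{ab} and \eqref{id}. Where $\zeta<\vr_1$, we have $\beta=\beta'=\theta=0$ and $f=-aX$, so \eqref{down} applies. The indicator function of $\{\zeta>\vr_++\iota\}$ is itself $\Os$, by \eqref{coer} and \eqref{zeta}. As $f$ and $D_3f$ are bounded, we may replace $\zeta$ by $\vr$:
\begin{equation}\label{adj}
\vr D_3f+\big(2g(\vr)-\vr g'(\vr)\big)f=\theta(\vr)g(\vr)+\Os .
\end{equation}

We test \eqref{wmom} with
\[
\phi=\ep\,\varphi X\vc e_3 .
\]
This is allowed by mollification. Indeed, for fixed $\ep$, the functions $\phi,\nabla\phi,\nabla\Div\phi$ are bounded, and $\partial_t\phi\in L^2(0,T;L^\infty)$ by \eqref{dX}. For the terms containing $\mathbb M$ we use only the bound $|\nabla\phi|\le C_W(|\varphi|+\ep|\nabla\varphi|)$, whose right-hand side is continuous. These terms are covered by \eqref{O2}.

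\emph{Step 3: the inertial and viscous terms vanish.} By \eqref{dX} and \eqref{b1}, $\|DX\|_{L^2}\le C\sqrt\ep$. As $DX$ is bounded, $\nabla\phi\to0$ in $L^\infty(0,T;L^k)$ for every $k<\infty$. Since $\vr|\vc u|^2$ is bounded in $L^1(0,T;L^{6/5}_{loc})$, the convective and viscous terms tend to zero.

For the time derivative, \eqref{dX} gives $|\partial_t\phi|\le CK_\ep*(h_1+h_2)$ with $h_1=\ep|\vc u||\nabla\vr|$ and $h_2=\ep|\Div\vc u|$. We have
\[
\|h_1\|_{L^{3/2}}\le C\sqrt\ep\|\vc u\|_{H^1},\qquad\|h_2\|_{L^2}\le C\ep\|\vc u\|_{H^1}.
\]
So the essential sets contribute at most $C\sqrt\ep\|\vc u\|_{H^1}^2$ to $\int\vr|\vc u||\partial_t\phi|$. On $A_{res}$ take $1/k=5/6-1/\gamma$, so that $k\in(3/2,3)$. By \eqref{b2} and Young's inequality, the contribution is at most
\begin{multline*}
C\|\vc u\|_{L^6}\big(\ep^{1/\gamma}\|K_\ep*h_1\|_{L^k}+\ep^{1/2}\|K_\ep*h_2\|_{L^3}\big)\\
\le C\|\vc u\|_{L^6}\big(\ep^{\frac1\gamma+\frac3k-2}\|h_1\|_{L^{3/2}}+\|h_2\|_{L^2}\big)\le C\ep^{1-2/\gamma}\|\vc u\|_{H^1}^2 .
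\end{multline*}
Since $\gamma>2$, we obtain $\iint\vr\vc u\cdot\partial_t\phi\to0$.

\emph{Step 4: the Korteweg stress.} In $\langle\mathbb K,\nabla\phi\rangle$, the terms with a derivative on $\varphi$ are bounded by $C(|p(\vr)|+\ep^2|\nabla\vr|^2+\ep\vr|\nabla\vr|)$ on a compact set. They tend to zero in $L^1$. Hence $\langle\mathbb K,\nabla\phi\rangle=\ep^{-1}\iint\varphi\,\Xi+o(1)$, where
\begin{align*}
\Xi={}&\big(p+\tfrac32(D_3\vr)^2\big)f+\vr D_3\vr\,D_3f\\
&+\tfrac12|D'\vr|^2f+\vr D'\vr\cdot D'f+D_3\vr\,D'\vr\cdot D'X .
\end{align*}
The second line is $\Os^2$. Indeed, each of $\vr$ and $D_3\vr$ is a bounded function plus $\Os$, while $D'f$ and $D'X$ are both bounded and $\Os$.

In the first line, with $g=g(\vr)$, substitute $D_3\vr=g+r$ and
\[
\vr gD_3f=D_3(\vr gf)-(g+\vr g')(g+r)f .
\]
This gives
\[
\Xi=D_3(\vr gf)+\big(p+\tfrac12g^2-\vr gg'\big)f+r\big(\vr D_3f+(2g-\vr g')f\big)+\Os^2 .
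\]
The factor $p+\frac12g^2-\vr gg'$ vanishes for $\vr\in I$, and is $\Os^2$ by \eqref{growth} and \eqref{coer}. By \eqref{adj}, therefore,
\[
\Xi=D_3(\vr gf)+\theta(\vr)g(\vr)r+\Os^2 .
\]
The first term contributes $-\iint\partial_3\varphi\,\vr gf$, which tends to zero by \eqref{b2}. Together with Step 3 and \eqref{O2}, this proves the proposition with $\theta g$ in place of $g$.

\emph{Step 5: the weight $(1-\theta)g$.} Repeat Steps 2--4 with $J=[\vr_--\iota,\vr_4]$ and
\[
a(y)=\frac{\vr_-\,g(y)}{y(\vr_--y)},\qquad\beta'(y)=\frac{1-\theta(y)}{y\,a(y)}\qquad\text{on }J,
\]
where now $a\le-a_0<0$ on $\R$ and $\beta=0$ on $[\vr_3,\infty)$. Identity \eqref{id} still holds, and $X$ is obtained by integrating from $x_3=+\infty$. If $\zeta(x)>\vr_4$ and $X(x)\neq0$, then $\zeta$ descends from $\vr_4$ to $\vr_3$ further along the line. So $X\one_{\zeta>\vr_4}=\Os$, which replaces \eqref{down}. The rest is unchanged. Adding the two estimates ends the proof.
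\end{proof}

\subsection{The limit passage in the momentum equation}

We have $D\vr=g(\vr)\vc e+(D'\vr,r)$ and $|g(\vr)\nabla\vr-\nabla\psi(\vr)|\le C_Wd_\ep$. Using $g^2=gD_3\vr-gr$ and \eqref{coer}, we find
\[
\ep\nabla\vr\otimes\nabla\vr=\vc e\otimes\nabla\psi(\vr)+\nabla\psi(\vr)\otimes\vc e+\Big(\frac{gr}\ep-\vc e\cdot\nabla\psi(\vr)\Big)\vc e\otimes\vc e+O(d_\ep).
\]
By Proposition \ref{equi}, as measures on $(0,T)\times\R^3$,
\[
\big|\mathfrak N-\sigma\big(\vc e\otimes\nabla\chi+\nabla\chi\otimes\vc e-(\vc e\cdot\nabla\chi)\,\vc e\otimes\vc e\big)\big|\le C_W(\mathfrak e-\sigma\vc e\cdot\nabla\chi).
\]
All these measures have densities with respect to $\mathfrak e$. At $\mathfrak e$-a.e. point, the inequality between the densities holds for a countable dense set of directions $\vc e$, hence for all of them. Choose $\vc e=\vc n$ at that point, or any $\vc e$ if the density of $|\nabla\chi|$ vanishes there. We get
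\begin{equation}\label{linear}
\big|\mathfrak N-\sigma\vc n\otimes\vc n|\nabla\chi|\big|\le C_W\big(\mathfrak e-\sigma|\nabla\chi|\big).
\end{equation}
Define
\begin{equation}\label{defects}
\mathfrak R=\mathfrak N-\sigma\vc n\otimes\vc n|\nabla\chi|+\mathfrak K,\qquad
\mathfrak d(t)=\big(\mathfrak e-\sigma|\nabla\chi|+\tfrac12\operatorname{tr}\mathfrak K\big)(t)(\R^3).
\end{equation}
Then $|\mathfrak R(t)|(\R^3)\le C_W\mathfrak d(t)$ for a.e. $t$. For solenoidal test functions, the multiples of $\mathbb I$ drop out of \eqref{wmom}, and $\nabla\Phi_0$ drops out of the initial term. In the limit we obtain \eqref{lmom}.

\section{The relative energy inequality}\label{rei}

It remains to subtract the acoustic energy. Let $Z_0=(q_0,\nabla\Phi_0)\in\mathcal H$, so that $E_{ac}=\frac12\|Z_0\|^2$. Fix $G\in\mathcal H_c$, take $(\tilde q,\vc w)$ and $N$ from Section \ref{ac}, and define the relative energy
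\[
\mathcal E_\ep(t)=E_\ep(t)-\Pi(t)+N(t),\qquad\Pi(t)=\int\vr\vc u\cdot\vc w+s\tilde q\,dx .
\]
Fix $R$ so large that \eqref{wave} holds and $\mathcal U_0(\tau)G$ vanishes on $B_L$ for $\tau\ge R$. Put $t_R=R\sqrt\ep$. We shall let $\ep\to0$, then $R\to\infty$, and finally $\mathcal WG\to Z_0$.

\subsection{The initial layer}

Consider \eqref{L1}--\eqref{L2} for $\tau=t/\sqrt\ep\in[0,R]$. By \eqref{b4}, $\int_0^R\|\vc u\|_{L^2}^2d\tau\le CR+C\ep^{1/6}$. Also $\int_0^R\|F\|_{L^1}d\tau\to0$, and the right-hand side of \eqref{L2} tends to zero in distributions. By \eqref{conv}, $\vr\to\vr_0$ and $\one_{A_+}\to\chi_0$ in $L^2_{loc}$, uniformly in $\tau$.

Along a subsequence, $(s,\vr\vc u)$ therefore converges in distributions, uniformly in $\tau$, to a pair $(\kappa_0q,\vc m)\in L^\infty(0,R;L^2)$ satisfying
\[
\kappa_0\partial_\tau q+\Div(\vc m/\vr_0)=0,\qquad\partial_\tau\vc m+\nabla q=0,\qquad(q,\vc m)(0)=(q_0,\vc m_0).
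\]
Such solutions are unique, because $C_c^\infty$ is a core for the skew-adjoint generator, whose domain is $H^1\times H(\Div)$ in the variables $(q,\vc m/\vr_0)$. Thus $\vc m=\vr_0\vc v_0+\nabla\Phi$ with $(q,\nabla\Phi)=\mathcal U(\tau)Z_0$.

On the other hand, $(\tilde q,\vr_-\vc w)(t_R)\to\mathcal U_0(R)G$ in the Schwartz class. The second component of this limit is a gradient vanishing on $B_L$, so it is orthogonal to $\vr_0\vc v_0$. It follows that
\begin{equation}\label{layer}
\Pi(t_R)\to\langle\mathcal U(R)Z_0,\mathcal U_0(R)G\rangle=\langle Z_0,\mathcal WG\rangle,\qquad N(t_R)\to\tfrac12\|\mathcal WG\|^2 .
\end{equation}

\subsection{The outgoing wave}

Test \eqref{L1} with $\tilde q$ and \eqref{L2} with $\vc w$, and use \eqref{corr}. The result is
\begin{equation}\label{Pi}
\Pi'+2\mathcal D(\vc u,\vc w)=\frac1{\sqrt\ep}\int\Big(1+b-\frac\vr{\vr_-}\Big)\vc u\cdot\nabla\tilde q+\Big(q_\ep-\frac s{\kappa_-}\Big)\Div\vc w\,dx+\mathcal R,
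\end{equation}
where
\begin{align*}
\mathcal R={}&\int\nabla\vc w:d\mathbb T+\int\frac{F\tilde q}{\sqrt\ep}+2\alpha(\vr-\vr_-)\vc u\cdot\Delta\vc w\,dx\\
&+\int\ep\vr\nabla\vr\cdot\nabla\Div\vc w+\sqrt\ep\,\alpha^2s\,\Delta^2\tilde\Phi\,dx .
\end{align*}
By Section \ref{ub} and \eqref{disp},
\[
|\mathcal R|\le C_G\big((1+\|\vc u\|_{H^1})(1+\tau)^{-1}+\sqrt\ep\big),
\]
and the time integral of this bound is $O(\ep^{1/4})$.

The integrand in \eqref{Pi} vanishes on $A_-$. By \eqref{b2}, the contribution of $A_{res}$ obeys the same bound as $\mathcal R$. On $A_+$, both $\vc u$ and $s$ are bounded in $L^\infty(0,T;L^2)$. By \eqref{disp}, the contribution of $A_+$ is at most
\[
\frac{C_G}{\sqrt\ep\,(1+\tau)}\,Y(t)^{1/2},\qquad Y(t)=\int_{A_+}\frac{dx}{1+(|x|-c\tau)^2}.
\]

To estimate $Y$ we use that the liquid moves much more slowly than sound. In \eqref{ren} take $B\ge0$, with $B(\vr)=0$ on $A_-$ and $B(\vr)=1$ on $A_+$. Since $\R^3\setminus A_-$ has bounded measure, $B(\vr)$ and $B(\vr)\vc u$ are bounded in $L^\infty(0,T;L^1)$. The right-hand side of \eqref{ren} is bounded in $L^2(0,T;L^1)$. Testing with $\arctan(|x|-ct/\sqrt\ep)$ gives
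\[
\frac c{\sqrt\ep}\int_0^TY\,dt\le C .
\]
By the Cauchy--Schwarz inequality in $\tau\ge R$, the contribution of $A_+$ over $(t_R,T)$ is at most $C_GR^{-1/2}$, with $C_G$ independent of $R$.

Combining this with \eqref{ei}, \eqref{N}, \eqref{layer} and \eqref{Pi}, we obtain, for a.e. $t>t_R$,
\begin{equation}\label{relen}
\mathcal E_\ep(t)+\int_{t_R}^t\mathcal D(\vc u-\vc w,\vc u-\vc w)\le E_0-E_{ac}+\frac12\|Z_0-\mathcal WG\|^2+\frac{C_G}{\sqrt R}+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{main1}}

Let $\omega\in C_c(\R^3;[0,1])$. The set $\operatorname{supp}\omega\cup(\R^3\setminus A_-)$ has bounded measure, so its contribution to $\Pi$ and $N$ is $O((1+\tau)^{-1})$. On $A_-$ we can write $W/\ep=s^2/(2\kappa(\vr))$, with $\kappa>0$ and $|\kappa(\vr)-\kappa_-|\le C|\vr-\vr_-|$. Completing the squares, the density of $\mathcal E_\ep$ on $A_-$ is at least $-C|\vr-\vr_-|(|\vc w|^2+\tilde q^2)$, whose integral is $O(\sqrt\ep)$. Hence
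\[
\mathcal E_\ep(t)\ge\int\omega\big(\tfrac12\vr|\vc u|^2+e_\ep\big)dx+\frac12\int\omega\,d\operatorname{tr}\mathbb M-o(1),
\]
uniformly for $t$ away from $0$.

By \eqref{disp}, $\vc w\rightharpoonup0$ in $L^2(0,T;H^1)$. Integrate \eqref{relen} against a nonnegative test function of time and let $\ep\to0$, using lower semicontinuity for the dissipation. Then let $\omega\uparrow1$ and $R\to\infty$. With $\mathfrak d$ from \eqref{defects}, we get \eqref{lei} with
\[
E=E_0-E_{ac}+\tfrac12\|Z_0-\mathcal WG\|^2 .
\]
By Lemma \ref{complete}, the last term can be made arbitrarily small. This proves Theorem \ref{main1}. \qed

\section{The weak to strong limit}

We now compare $(\chi,\vc v)$ with the classical solution. The computation is that of Fischer and Hensel \cite{FH} for equal viscosities. We carry it out because their varifold solutions do not include the defect $\mathfrak R$.

\subsection{Test functions}

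Write $\dot h=\partial_th+\vc V\cdot\nabla h$, $\mathbb A=(\partial_jV_i)_{ij}$ and $\vc z=\vc v-\vc V$. Let $d$ be the signed distance to $\Gamma(t)$, positive in $\Omega(t)$, and put $\hat d=\min(|d|,1)$. In a fixed tubular neighbourhood $d$ is smooth. Define
\[
\xi=\eta(d)\nabla d,
\]
where the smooth cut-off $\eta$ restricts $\xi$ to that neighbourhood, $\eta(0)=1$, and $0\le\eta(d)\le1-\hat d^2/C$. Let $\vartheta$ be a smooth monotone truncation of $-d$, locally constant outside the neighbourhood, with $|\vartheta|$ comparable to $\hat d$.

The function $\dot d$ vanishes on $\Gamma$ and has Lipschitz gradient. So $\dot d=O(\hat d)$, and the tangential part of $\nabla\dot d=(\nabla d)^{\cdot}+\mathbb A^T\nabla d$ is $O(\hat d)$. Since $\nabla d\cdot(\nabla d)^\cdot=0$ and $\eta'(0)=0$, we deduce
\begin{equation}\label{xi}
\dot\xi+\mathbb A^T\xi-(\xi\cdot\mathbb A\xi)\xi=O(\hat d),\qquad\xi\cdot\dot\xi=O(\hat d^2),\qquad|\dot\vartheta|\le C|\vartheta| .
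\end{equation}
For any unit vector $\vc n$,
\begin{equation}\label{tilt}
|\vc n-\xi|^2+(1-|\xi|^2)+\hat d^2\le C(1-\xi\cdot\vc n).
\end{equation}
We use the nonnegative functionals
\[
\mathcal E=\int\frac12\vr_\chi|\vc z|^2dx+\sigma\int(1-\xi\cdot\vc n)\,d|\nabla\chi|+\mathfrak d,\qquad
\mathcal B=\int(\chi-\bar\chi)\vartheta\,dx .
\]

The field $\vc V$ is admissible in \eqref{lmom}, by mollification and a solenoidal cut-off at infinity. We also test the transport equation with $|\vc V|^2/2$ and with $\Div\xi$. Finally, $\vc H=-(\Div\xi)\xi$ on $\Gamma$, so testing \eqref{target} with $\vc z$ gives
\[
\int\vr_{\bar\chi}\dot{\vc V}\cdot\vc z+\mu\nabla\vc V:\nabla\vc z\,dx=\sigma\int\bar\chi\,\vc z\cdot\nabla\Div\xi\,dx .
\]
Combine these identities with \eqref{lei}, and use $\vc V\cdot\nabla\Div\xi=\Div(\vc V\cdot\nabla\xi-\mathbb A\xi)$. The initial terms cancel by \eqref{data2}, because $E=E_0-E_{ac}$. For a.e. $t$ we obtain
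\begin{equation}\label{RE}
\mathcal E(t)+\mu\int_0^t\|\nabla\vc z\|_{L^2}^2\le\int_0^t(\mathcal R_1+\mathcal R_2+\mathcal R_3),
\end{equation}
where
\begin{align*}
\mathcal R_1&=-\int\vr_\chi\vc z\cdot\mathbb A\vc z\,dx-\int\mathbb A:d\mathfrak R,\\
\mathcal R_2&=-\sigma\int\vc n\cdot\big(\dot\xi+\mathbb A(\vc n-\xi)\big)\,d|\nabla\chi|,\\
\mathcal R_3&=\int(\chi-\bar\chi)\,\vc z\cdot\big(\sigma\nabla\Div\xi-(\vr_+-\vr_-)\dot{\vc V}\big)dx .
\end{align*}

\subsection{The convective term and the defect}

Since $|\mathfrak R|(\R^3)\le C_W\mathfrak d$, we have $|\mathcal R_1|\le C\mathcal E$. This is where the linear bound \eqref{linear} is needed.

\subsection{Terms depending on the interface}

Put $\vc y=\vc n-\xi$. By \eqref{xi},
\[
\vc n\cdot\dot\xi+\vc n\cdot\mathbb A\vc y=\vc y\cdot\mathbb A\vc y+(\xi\cdot\mathbb A\xi)(\xi\cdot\vc y)+O(\hat d|\vc y|+\hat d^2).
\]
As $\xi\cdot\vc y=(\xi\cdot\vc n-1)+(1-|\xi|^2)$, inequality \eqref{tilt} gives $|\mathcal R_2|\le C\mathcal E$.

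Next, $\int\bar\chi\,\vc z\cdot\nabla\vartheta=0$, since $\vc z$ is solenoidal and $\vartheta=0$ on $\Gamma$. The two transport equations give $\mathcal B(0)=0$ and $\mathcal B'=\int(\chi-\bar\chi)(\dot\vartheta+\vc z\cdot\nabla\vartheta)$. Hence
\[
|\mathcal R_3|+|\mathcal B'|\le C\mathcal B+C\int|\chi-\bar\chi||\vc z|\,dx .
\]
The last integral is at most $C\mathcal B^{1/2}\|\vc z\|_{H^1}$. Outside the tubular neighbourhood this is the Cauchy--Schwarz inequality. Inside, on each normal segment $\ell$ we have
\[
\Big(\int_\ell|\chi-\bar\chi|\Big)^2\le C\int_\ell|\chi-\bar\chi||d|,\qquad\sup_\ell|\vc z|^2\le C\int_\ell|\vc z|^2+|\nabla\vc z|^2,
\]
and we integrate over $\Gamma$. Therefore
\[
|\mathcal R_3|+|\mathcal B'|\le C(\mathcal E+\mathcal B)+\mu\|\nabla\vc z\|_{L^2}^2 .
\]

\subsection{Proof of Theorem \ref{main2}}

By \eqref{RE} and these estimates, $(\mathcal E+\mathcal B)(t)\le C\int_0^t(\mathcal E+\mathcal B)$. Gronwall's lemma gives $\chi=\bar\chi$, $\vc v=\vc V$ and $\mathfrak d=0$.

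In particular $\mathfrak K=0$, so $\sqrt{\vr_\ep}\vc u_\ep\to\sqrt{\vr_{\bar\chi}}\vc V$ in $L^2(0,T;L^2_{loc})$. Since $\int_{A_{res}}|\vc u_\ep|^2\le C\ep^{2/3}\|\nabla\vc u_\ep\|_{L^2}^2$, it follows from \eqref{conv} that $\vc u_\ep\to\vc V$ in the same space.

Also $\mathfrak e=\sigma\delta_\Gamma$. Every weak limit of $e_\ep$ alone is at least $\sigma\delta_\Gamma$, so $\mathbb M_\ep\to0$ and $e_\ep\to\sigma\delta_\Gamma$. The convergence of the capillary stress follows from \eqref{linear}. The limits do not depend on the subsequence, so the whole family converges. \qed

\section{Conclusion}

Two-phase incompressible flow with surface tension is the limit of the Navier--Stokes--Korteweg system throughout the life span of the classical solution, also for ill-prepared data. Sound affects the limit only through the projection $\vc m_0\mapsto\vc v_0$.

We have not treated viscosities that differ between the phases, and the proof gives no rate. After a singularity forms, the limit is known only to be dissipative. Whether its defect $\mathfrak R$ vanishes then remains open.

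\end{document}
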